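\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gt}{\mathrm{gt}}
\newcommand{\eps}{\varepsilon}

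\begin{document}

\title[A Hurwitz type bound for the nilpotently Jordan property]
{A Hurwitz type bound for the index of nilpotent subgroups in finite birational automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $d$ dimensional variety over a field of characteristic zero, and let $X_\gt$ be its maximal quotient of general type. We prove that every finite subgroup of $\Bir(X)$ has a normal nilpotent subgroup of class at most $d-\dim X_\gt$ and of index at most $C(d)\vol(K_{X_\gt})$. In particular, if $X$ has no quotient of general type, then the index is bounded in terms of the dimension alone. The bound on the class and the exponent of the volume are both optimal.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
Let $X$ be a geometrically integral variety over a field of characteristic zero. A \emph{general type quotient} of $X$ is a dominant rational map, defined over the algebraic closure, to a positive dimensional variety of general type. If there is such a quotient, then there is a largest one, $X\dashrightarrow X_\gt$ (Proposition \ref{gt}), and we write $v(X)$ for the canonical volume of a smooth projective model of $X_\gt$. Otherwise we let $X_\gt$ be a point and put $v(X)=1$.
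\end{defn}

\begin{thm}
\label{main}
For every $d$ there is a constant $C(d)$ with the following property. Let $X$ be a $d$ dimensional geometrically integral variety over a field of characteristic zero. Then every finite group $G\leqq\Bir(X)$ has a normal nilpotent subgroup $H$ of class at most $d-\dim X_\gt$ such that
\[
|G:H|\leqq C(d)\,v(X).
\]
\end{thm}

\begin{thm}
\label{sharp}
For every $d\geqq1$ and every prime $p\geqq d$ there is a $d$ dimensional complex variety without general type quotients on which a finite $p$-group of nilpotency class at least $d$ acts faithfully.
\end{thm}

A proper subgroup of a $p$-group has index at least $p$. Taking products with a fixed variety of general type, we see that the class in Theorem \ref{main} cannot be lowered for any values of $d$ and $\dim X_\gt$. For some varieties the proof yields an Abelian subgroup.

\begin{cor}
\label{CY}
Let $X$ be a smooth complex projective variety of dimension $d\geqq2$ with $K_X\equiv0$ and with slope stable tangent bundle, for example an irreducible Calabi--Yau or hyperk\"ahler manifold. Then every finite subgroup of $\Bir(X)$ has an Abelian subgroup whose index is bounded in terms of $d$.
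\end{cor}

\begin{rem}
\label{C}
We may work over $\CC$. Indeed, $X$ and $G$ are defined over a countable algebraically closed field. The formation of $X_\gt$ commutes with extensions of algebraically closed fields, because a general type quotient over the larger field specializes to one of the same dimension over the smaller field.
\end{rem}

Theorem \ref{main} joins two lines of research. The first goes back to the bound $84(g-1)$ of A. Hurwitz. It was extended to all dimensions by C. D. Hacon, J. McKernan and C. Xu (\cite{HMX13}), who proved that $|\Bir(X)|\leqq c(d)\vol(K_X)$ when $X$ is of general type.

The second concerns analogues of Jordan's theorem on finite linear groups, and begins with J.-P. Serre (\cite{Se09}) and V. L. Popov (\cite{Po11}). Yu. Prokhorov and C. Shramov (\cite{PS14}, \cite{PS16}) found Abelian subgroups of bounded index when $X$ is rationally connected or non-uniruled, and solvable ones in general. They relied on the boundedness of Fano varieties, now a theorem of C. Birkar (\cite{Bi21}). An example of Yu. G. Zarhin (\cite{Za14}) shows that Abelian subgroups do not always suffice. A. Guld obtained nilpotent subgroups of class at most $d$ in \cite{Gu19}, and of class at most two in \cite{Gu20}.

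For rationally connected varieties the index in these results only depends on $d$. In general it depends on $X$ through the non-uniruled base of the maximal rationally connected fibration, where invariants such as the rank of a N\'eron--Severi group enter the bound. Theorem \ref{main} strengthens the theorem of \cite{Gu19} by replacing this dependence with the single factor $v(X)$. It does not contain the class two theorem of \cite{Gu20}, which concerns a fixed variety. By Theorem \ref{sharp}, class two is incompatible with a uniform index as soon as $d\geqq3$, and the original bound $d$ is the right one. The constant $C(d)$ that we obtain is not effective.

The proof runs as follows. By \cite{HMX13} we may assume that $X$ has no general type quotients. We look for a $G$-equivariant fibration $X\dashrightarrow Y$ such that the subgroup acting along the fibres is central up to bounded index, and then use induction on the dimension. For uniruled $X$ such a fibration is constructed in \cite{Gu19}, so the new case is the non-uniruled one. There we take an equivariant fibration with the smallest fibres that are not of general type. We show that either the fibres are Abelian varieties, or the group acting along them has bounded order (Theorem \ref{primitive}). The key step produces an action of an Abelian variety from a large finite Abelian group $A$ acting on a variety $W$, by means of a Wronskian estimate for the Seshadri constants of the diagonal quotients $W^t/A$. Abelian fibres are controlled by a uniform bound on torsion over function fields (Theorem \ref{torsion}). The abundance conjecture is not used.

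Several ideas come from elsewhere. The construction of fibrations from base loci follows \cite{EKL95}, \cite{Na03} and \cite{HK03}; see also \cite{AI20}. The plan of bounding the Seshadri constants of diagonal quotients polynomially in $t$, and playing this against exponential growth of degrees, is borrowed from the work \cite{OAI26} on index one covers of Calabi--Yau varieties, although we use no statement from there. Theorem \ref{torsion} is a variant of the theorem of N. Looper and J. W. Yap (\cite{LY26}, see also \cite{GG26}) for function fields of curves. We need bases of arbitrary dimension, so we include a proof. It follows their strategy, which goes back to \cite{HS88}.

Section \ref{P} collects known facts. Section \ref{FGV} contains the geometric constructions and the proof of Theorem \ref{sharp}. Section \ref{AV} is about torsion. The remaining results are proved in Section \ref{PMT}.

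\section{Preliminaries}
\label{P}

\subsection{Nilpotent groups}

The trivial group has class zero. The next lemma is extracted from Section 4 of \cite{Gu19}.

\begin{lem}
\label{Hall}
Let $G$ be a finite group all of whose subgroups can be generated by $r$ elements. Let $N$ be a normal subgroup of order at most $J$ such that $G/N$ is nilpotent of class at most $c$. Then $G$ has a nilpotent subgroup of class at most $c$ whose index is bounded in terms of $r$, $J$ and $c$.
\end{lem}

\begin{proof}
We may assume that $c\geqq1$ and, after passing to the centralizer of $N$, that $N$ is central. The iterated commutator of $c+1$ elements then takes values in $N$ and is multiplicative in each variable. Let $g_1,\dots,g_r$ generate $G$. The common kernel of the homomorphisms $g\mapsto[g_{i_1},\dots,g_{i_c},g]$ has class at most $c$ and index at most $J^{r^c}$.
\end{proof}

We use two more classical facts. The order of a finite group is bounded in terms of the largest order of its Abelian subgroups. A finite group of automorphisms of a complex Abelian variety which fix the origin has order bounded in terms of the dimension (Minkowski).

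\subsection{Fibrations}

A point of a complex variety is \emph{very general} if it is generic over a countable algebraically closed field $k_0$ of definition of the objects under discussion. Any two very general points are conjugate under $\Aut(\CC/k_0)$.

A \emph{fibration} is a dominant rational map $X\dashrightarrow Y$ such that $K=\CC(Y)$ is algebraically closed in $\CC(X)$. We identify it with this subfield. Its \emph{fibre} $F$ is the geometric generic fibre. Under a suitable isomorphism $\overline K\cong\CC$, it becomes the closure of the fibre through a very general point, and we use both descriptions. A fibration is \emph{canonical} for some data on $X$ if it is preserved by all automorphisms of the data, including those that act non-trivially on $\CC$.

Let $G$ be a group of automorphisms of the field $\CC(X)$ which preserve $\CC$ and $K$. Suppose that a fibration $F\dashrightarrow F'$ is preserved by all automorphisms of $\overline K(F)=\CC(X)\otimes_K\overline K$ that extend elements of $G$. By Galois descent, $\overline K(F')$ is spanned over $\overline K$ by its intersection with $\CC(X)$. This intersection defines a $G$-equivariant fibration of $X$ which has the same fibre as $F\dashrightarrow F'$. We call it the \emph{refinement} of $X\dashrightarrow Y$ by $F\dashrightarrow F'$. In particular, we may refine by any fibration of $F$ which is canonical for $G$-invariant data coming from $X$.

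\subsection{The maximal general type quotient}

The following is well known (compare \cite{Ca04}).

\begin{prop}
\label{gt}
Every variety $X$ has a canonical fibration $X\dashrightarrow X_\gt$, whose base is a point or of general type, and through which all general type quotients factor. Its fibre has no general type quotients.
\end{prop}

\begin{proof}
By \cite{Vi83}, if the base and the fibre of a fibration are of general type, then so is the total space. Let $Y_1,Y_2$ be general type quotients, and let $Y$ be the image of $X$ in $Y_1\times Y_2$. The components of a very general fibre of $Y\to Y_1$ are subvarieties of $Y_2$ through very general points, so they are points or of general type. Generically finite covers of varieties of general type are of general type. Hence $Y$ is of general type, and the Stein factorization of a general type quotient of maximal dimension is the required fibration. If its fibre $F$ had a general type quotient, then refining by $F\dashrightarrow F_\gt$ would give a larger general type quotient of $X$.
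\end{proof}

\begin{thm}[\cite{HMX13}]
\label{HMX}
There is a constant $c(n)$ such that $|\Bir(X)|\leqq c(n)\vol(K_X)$ for every smooth projective $n$-fold $X$ of general type. In particular $\vol(K_X)\geqq1/c(n)$.
\end{thm}

\subsection{Non-uniruled varieties}

By \cite{BDPP13}, a divisor on a smooth projective variety $W$ is pseudo-effective if and only if it is non-negative on all movable curve classes, and $K_W$ is pseudo-effective if and only if $W$ is non-uniruled.

\begin{thm}
\label{CP}
Let $W$ be smooth, projective and non-uniruled. If $\cG$ is a rank $r$ subsheaf of a direct sum of copies of $\Omega_W^{\otimes j}$, then $rjK_W-c_1(\cG)$ is pseudo-effective.
\end{thm}

\begin{proof}
Torsion free quotients of $\Omega_W$ have pseudo-effective determinants (\cite{CP19}). So the maximal slope of $\Omega_W$ with respect to a movable class $\alpha$ is at most $K_W\cdot\alpha$. Maximal slopes are additive in tensor products (\cite{GKP16}).
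\end{proof}

\begin{thm}[\cite{Ha88}]
\label{Han}
A non-uniruled variety $X$ has a smooth projective model on which an Abelian variety $\Bir^0(X)$ acts regularly and faithfully, such that the general members of any irreducible algebraic family of birational automorphisms of $X$ lie in a single coset of the normal subgroup $\Bir^0(X)\leqq\Bir(X)$.
\end{thm}

The general orbits of $\Bir^0(X)$ are the fibres of a canonical fibration, which we call the \emph{orbit fibration}. Finally we recall subadjunction. In its statement the pair only has to be log canonical at the generic point of the centre.

\begin{thm}[Theorem 1.2 in \cite{FH23}]
\label{adj}
Let $X$ be a normal projective variety, and let $\Delta$ be an effective $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. If $W$ is the normalization of a log canonical centre of $(X,\Delta)$, then $(K_X+\Delta)|_W\sim_\QQ K_W+B+M$, where $B$ is effective and $M$ is the push-forward of a nef $\QQ$-divisor from a higher birational model of $W$.
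\end{thm}

\section{Finite group actions on varieties}
\label{FGV}

\subsection{Seshadri constants and fibrations}

Let $V$ be a normal projective $n$-fold, $L$ an ample $\QQ$-divisor on it, and $x\in V$ a very general point. The \emph{ratio} of an irreducible curve $C\ni x$ is $(L\cdot C)/\mult_xC$. The Seshadri constant $\eps(V)$ is the infimum of these ratios. Let $\tau(V)$ be the supremum of $\mult_xD$ over all effective $D\sim_\QQ L$. We write $\deg Z=L^{\dim Z}\cdot Z$. For every subvariety $Z\ni x$ we have (Section 5.1 of \cite{La04}, and a count of jets)
\begin{equation}
\label{basic}
\eps(V)^{\dim Z}\leqq\deg Z,\qquad \deg V\leqq\tau(V)^n.
\end{equation}
If $f\colon V\to V'$ is a morphism and $L-f^*L'$ is nef, then $f$ does not increase the ratio of a curve $C$ which it does not contract. This follows from $\mult_xC\leqq\deg(f|_C)\mult_{f(x)}f(C)$.

For rational $s>0$, let $B_s(x)$ be the common zero set of all sections of $kL$ which vanish to order at least $ks$ at $x$, where $k$ runs over the sufficiently divisible integers. The function $b(s)=\dim_xB_s(x)$ is non-decreasing, and $b(s)<n$ for $s<\tau(V)$. Curves through $x$ of ratio less than $s$ lie in $B_s(x)$. We use the following differentiation lemma (Proposition 2.3 in \cite{EKL95}; for this form see Section 3 of \cite{AI20}).

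\begin{lem}
\label{diff}
Let $Z$ be a component of $B_s(x)$ through $x$, and let $s'>s$. A section of $kL$ of order at least $ks'$ at $x$ has order at least $k(s'-s)$ along $Z$.
\end{lem}

\begin{lem}
\label{gap}
Suppose that $b(s)=b(s')$ and $s'\geqq2s$. Then there is a fibration, canonical for $(V,L)$, whose fibre through $x$ coincides with $B_u(x)$ near $x$ for all $s\leqq u\leqq s'-s$.
\end{lem}

\begin{proof}
Let $Z\ni x$ be a component of $B_s(x)$ of dimension $b(s)$. It is also a component of $B_{s'}(x)$. A very general point $y$ of $Z$ is very general in $V$ and lies on no other component of $B_{s'}(x)$. Lemma \ref{diff} gives $B_u(y)\subseteq B_{s'}(x)$. Since $b(u)=\dim Z$, we get $B_u(y)=Z$ near $y$.

By conjugacy, for every very general $x$ the set $B_u(x)$ has a unique component $H_x$ through $x$, and this is independent of $u$. We have also seen that $H_y=H_x$ for very general $y\in H_x$. The assignment $x\mapsto H_x$ commutes with $\Aut(\CC/k_0)$, so it is given by a rational map to a Chow variety. The fibre of this map through $x$ is $H_x$.
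\end{proof}

Fix a rational $\eta>0$, and consider the fibrations whose fibre through a very general point $x$ contains every curve through $x$ of ratio at most $\eta$. The Stein factorization of the product of two such maps is again of this kind. So there is a unique one with smallest fibres. It is canonical, and we call it the \emph{$\eta$-fibration}. Its fibre has positive dimension if $\eta>\eps(V)$.

\begin{lem}
\label{eta}
If the fibre $H$ of the $\eta$-fibration has dimension $h\geqq1$, then $\deg H\leqq(2^h\eta)^h$.
\end{lem}

\begin{proof}
Replace $H$ by its normalization. By \eqref{basic} it suffices to show that $\tau(H)\leqq2^h\eta$. As $h\geqq1$, there is a curve of ratio at most $\eta$ through a very general point of $H$. If $\tau(H)>2^h\eta$, then the $h$ numbers $b(2\eta),b(4\eta),\dots,b(2^h\eta)$, computed on $H$, all lie in $\{1,\dots,h-1\}$. Thus $h\geqq2$ and two consecutive ones agree. Lemma \ref{gap} gives a canonical fibration of $H$ with smaller fibres which still contain all curves of ratio at most $\eta$. Refining by it contradicts minimality.
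\end{proof}

\subsection{Fibres with small canonical class}

A \emph{triple} $(X,L,A)$ consists of a normal projective non-uniruled variety $X$, a finite Abelian group $A\leqq\Aut(X)$ and an ample $\QQ$-divisor $L$ on $X/A$. Pull-backs of $L$ are also denoted by $L$. We write $K_X\leqq\delta L$ if $K_X+\Delta\sim_\QQ\delta L$ for some effective $\QQ$-divisor $\Delta$.

\begin{defn}
A sequence of triples $(X_i,L_i,A_i)$ of fixed positive dimension is \emph{admissible} if $1\leqq\eps(X_i/A_i)<2$ and $K_{X_i}\leqq\delta_iL_i$, where $\delta_i\to0$.
\end{defn}

\begin{prop}
\label{round}
Let $(X_i,L_i,A_i)$ be admissible. After passing to a subsequence, there are fibrations of the $X_i$, canonical for the triples, with the following property. If $W_i$ is the normalized fibre and $A_i'\leqq A_i$ is its stabilizer, then $(W_i,L_i,A'_i)$ is admissible and $\tau(W_i/A'_i)$ is bounded.
\end{prop}

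\begin{proof}
We use induction on $n=\dim X_i$. Put $V_i=X_i/A_i$. If $\tau(V_i)$ has a bounded subsequence, take the maps to a point. So suppose that $\tau(V_i)\to\infty$, and let $b_i$ be the function $b$ of $V_i$. Along a diagonal subsequence, $b_i(s)$ is eventually constant in $i$ for every integer $s$. The limit is non-decreasing in $s$, and it lies between $1$ and $n-1$ for $s\geqq2$. Hence there are $s\geqq2$, $1\leqq h<n$ and $s_i\to\infty$ such that $b_i(s)=b_i(s_i)=h$ for large $i$.

Lemma \ref{gap} gives a fibration of $V_i$ with $h$ dimensional fibre $H_i\ni x$. Take the Stein factorization of its composite with $X_i\to V_i$. The fibre $Z_i$ of the resulting fibration is a component of the preimage of $H_i$. Its normalization $W_i$ is non-uniruled, and $W_i/A'_i$ is the normalization of $H_i$. Since $H_i$ contains all curves through $x$ of ratio less than $2$, we have $1\leqq\eps(W_i/A'_i)<2$.

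For large and divisible $k$, the sections of $kL_i$ of order at least $k(s_i-s)$ at $x$ cut out $H_i$ set-theoretically near $x$. By Lemma \ref{diff} they have order at least $k(s_i-2s)$ along $H_i$. Pull this linear system back to $X_i$, and let $c$ be the log canonical threshold of its base ideal at the generic point of $Z_i$. Then $ck\leqq n/(s_i-2s)$, and we may assume that $c<1$. Write $K_{X_i}+\Delta_i\sim_\QQ\delta_iL_i$. The generic point of $Z_i$ is a smooth point of $X_i$ outside $\Delta_i$. So, for a general member $D$ of the system, $Z_i$ is a log canonical centre of $(X_i,\Delta_i+cD)$. In Theorem \ref{adj}, the divisor $M+L_i/i$ is $\QQ$-linearly equivalent to an effective one. Therefore
\[
K_{W_i}\leqq\Big(\delta_i+\frac{n}{s_i-2s}+\frac1i\Big)L_i.
\]
Thus $(W_i,L_i,A'_i)$ is admissible and has smaller dimension. Apply the inductive hypothesis to it and refine.
\end{proof}

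\subsection{Diagonal quotients}

Let $(X,L,A)$ be a triple of dimension $n$. Let $W\to X$ be an equivariant resolution. For $t\geqq1$ we let $A$ act diagonally on $X^t$, and we polarize $X^t/A$ by the sum $P$ of the pull-backs of $L$ along the $t$ maps to $X/A$.

\begin{lem}
\label{count}
Suppose that $\tau(X/A)\leqq1$ and $K_X\leqq\delta L$. Let $a>0$ be such that $aL$ is Cartier on $X/A$, and let $\cE=\Sym^j(\Omega_W^{\oplus(t-1)})\otimes\mathcal O_W(aL)$. Then
\[
\dim H^0(W,\cE)^A\leqq2\,(2a+2j\delta+1)^n\rk\cE.
\]
\end{lem}

\begin{proof}
For a non-zero subspace $S\subseteq H^0(W,\cE)^A$, let $r(S)$ be the rank of the subsheaf that it generates. Choose $S$ so that $\rho=\dim S/r(S)$ is maximal. Let $\cG$ be the subsheaf it generates, and put $r=r(S)$ and $m=\lfloor(\rho/2)^{1/n}\rfloor$. It suffices to prove that $m\leqq2(a+j\delta)$.

Take a very general point $x$ near which $\cG$ is a subbundle. The sections in $S$ of order at least $m$ at $x$ form a subspace $S'$ of dimension at least $r\rho-rm^n\geqq r\rho/2$. By maximality $r(S')\geqq r/2$. So we can choose $r$ generically independent sections in $S$, at least half of them in $S'$. Their wedge product defines an effective divisor $D\sim c_1(\cG)$ of multiplicity at least $rm/2$ at every point of the orbit $Ax$.

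By Theorem \ref{CP}, for rational $\theta>0$ the divisor $r((a+\theta)L+jK_W)-D$ is big, hence $\QQ$-linearly equivalent to an effective $D'$. Write $K_X+\Delta\sim_\QQ\delta L$. Push $D+D'$ forward to $X$, add $rj\Delta$, push forward to $X/A$ and divide by $|A|$. The result is effective and $\QQ$-linearly equivalent to $r(a+\theta+j\delta)L$, and it has multiplicity at least $rm/2$ at the image of $x$. As $\tau(X/A)\leqq1$, the claim follows when $\theta\to0$.
\end{proof}

\begin{prop}
\label{Wronski}
Let $t\geqq2$ and $\nu=nt$. If $\tau(X/A)\leqq1$ and $K_X\leqq\delta L$ with $0\leqq\delta\leqq1/(40\nu^2)$, then $\eps(X^t/A)\leqq40n^2t^3$.
\end{prop}

\begin{proof}
Put $R=40\nu^2t$, so that $t/R+\delta\leqq1/(20\nu^2)$, and suppose that $\eps(X^t/A)>R$. Let $k$ be large and divisible, and put $m=kR$. Then $kP$ separates $m$-jets at a very general point of $X^t/A$ (Theorem 5.1.17 in \cite{La04}). Choose a subspace $S\subseteq H^0(W^t,kP)^A$ of dimension $\rho=\binom{m+\nu}{\nu}$ which maps isomorphically onto the $m$-jets at some point. For a basis $\sigma_1,\dots,\sigma_\rho$ of $S$, the Wronskian
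\[
w=\det(\partial^\beta\sigma_l)_{|\beta|\leqq m,\ 1\leqq l\leqq\rho}
\]
is a non-zero section of the determinant of the bundle of $m$-jets of $kP$. Up to a scalar it does not depend on the basis. Since $\sum_{|\beta|\leqq m}|\beta|=\rho m\nu/(\nu+1)$, we have
\begin{equation}
\label{class}
\operatorname{div}(w)\sim\rho kP+\frac{\rho m}{\nu+1}K_{W^t}.
\end{equation}

Fix $a_1,\dots,a_t\in A$, and let $Z\cong W$ be the image of $y\mapsto(a_1y,\dots,a_ty)$. This embedding is equivariant because $A$ is Abelian. The conormal bundle of $Z$ is equivariantly isomorphic to $\Omega_W^{\oplus(t-1)}$, and $kP|_Z=ktL$. Filter $S$ by the order of vanishing along $Z$. By Lemma \ref{count}, the sections of order at least $m$ along $Z$ have codimension at most
\[
2\,(2kt+2m\delta+1)^n\binom{m-1+\nu-n}{\nu-n}
\]
in $S$. As $k\to\infty$, the quotient of this number by $\rho$ tends to a limit which is at most
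\[
2\big(2\nu(t/R+\delta)\big)^n\leqq\frac1{5\nu}<\frac1{2(\nu+1)}.
\]
Expanding the determinant in a basis adapted to this subspace, we find that the order of $w$ at every point of $Z$ is at least
\[
\rho m\Big(1-\frac1{2(\nu+1)}\Big)-\frac{\rho m\nu}{\nu+1}=\frac{\rho m}{2(\nu+1)}.
\]
This holds for all $a_1,\dots,a_t$. So it holds at every point of $(Ax)^t$, where $x\in W$ is very general.

Write $K_X+\Delta\sim_\QQ\delta L$. Push \eqref{class} forward to $X^t$, add $\rho m/(\nu+1)$ times the pull-backs of $\Delta$ from the $t$ factors, push forward to $(X/A)^t$ and divide by $|A|^t$. We get an effective divisor which is $\QQ$-linearly equivalent to $\lambda P$, where $\lambda=\rho k+\rho m\delta/(\nu+1)$. It has multiplicity at least $\rho m/(2\nu+2)$ at $(\bar x,\dots,\bar x)$, where $\bar x\in X/A$ is the image of $x$.

On the other hand, this multiplicity is at most $t\lambda\,\tau(X/A)$. Indeed, choose a basis of the sections of a multiple of $L$ whose leading forms at $\bar x$ are linearly independent. The $t$-fold products of its members form a basis on $(X/A)^t$, and their leading forms are again independent. But
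\[
t\lambda\leqq\rho m(t/R+\delta)\leqq\frac{\rho m}{20\nu^2}<\frac{\rho m}{2(\nu+1)},
\]
a contradiction.
\end{proof}

\begin{prop}
\label{action}
Let $(X_i,L_i,A_i)$ be admissible. Suppose that $\tau(X_i/A_i)$ is bounded and $\eps(X_i)\to\infty$. Then the number of elements of $A_i$ acting trivially on the base of the orbit fibration of $X_i$ tends to infinity.
\end{prop}

\begin{proof}
Let $n=\dim X_i$, and let $c$ be an integer with $\tau(X_i/A_i)\leqq c$. Fix $T$ so large that
\[
2^{T/n-1}>(2^n\eta)^n,\qquad\text{where }\eta=41cn^2T^3.
\]
We take $i$ large and drop it from the notation. For $t\leqq T$ put $V_t=X^t/A$, and let $H_t$ be the fibre of the $\eta$-fibration of $V_t$, of dimension $h_t$. Proposition \ref{Wronski}, applied to $L/c$, shows that $h_t\geqq1$. Projecting curves to the factors gives $\eps(V_t)\geqq1$ and $\eps(X^t)\geqq\eps(X)$. The projection $V_t\to V_{t-1}$ does not increase ratios, so it maps $H_t$ into a fibre $H_{t-1}$.

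We claim that $H_t\to H_{t-1}$ is generically finite onto its image. The general fibres of $V_t\to V_{t-1}$ are copies of $(X,L)$. If the general fibres of $H_t\to H_{t-1}$ had dimension $e\geqq1$, then by \eqref{basic} they would have degree at least $\eps(X)^e$, while the image has degree at least $1$. The polarization of $V_t$ is the sum of two nef divisors, pulled back from $V_{t-1}$ and from the last factor. Expanding its top power on $H_t$, we would get $\deg H_t\geqq\eps(X)^e$. For large $i$ this contradicts Lemma \ref{eta}.

Hence $n\geqq h_1\geqq\dots\geqq h_T\geqq1$ and $1\leqq\deg H_t\leqq(2^n\eta)^n$. If $h_t=h_{t-1}$, then $\deg H_t\geqq\deg(H_t\to H_{t-1})\cdot\deg H_{t-1}$. At least $T/n$ consecutive $h_t$ are equal. By the choice of $T$, the map $H_t\to H_{t-1}$ is birational for some $t\geqq2$. Fix this $t$.

Let $q$ be the induced fibration of $X^t$. Its fibre $\widetilde H$ is a component of the preimage of $H_t$, and it projects onto a component $S\subseteq X^{t-1}$ of the preimage of $H_{t-1}$. The projection $\widetilde H\to S$ is birational. Indeed, two general points of $\widetilde H$ with the same image in $S$ have the same image in $H_t$. So they differ by an element of $A$ which fixes a general point of $S$, and such an element is trivial.

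Let $Q$ be the closure of $q(S\times X)$. By what we have just shown, $(s,x)\mapsto(s,q(s,x))$ is a birational map $S\times X\dashrightarrow S\times Q$. Thus $\varphi_s=q(s,\cdot)\colon X\dashrightarrow Q$ is birational for general $s\in S$. By Theorem \ref{Han}, $\varphi_s^{-1}\varphi_{s'}\in\Bir^0(X)$ for general $s,s'$. Two general points $(s,x)$, $(s',x')$ of $\widetilde H$ satisfy $\varphi_s(x)=\varphi_{s'}(x')$. So the last coordinates of the general points of $\widetilde H$ lie in a single orbit of $\Bir^0(X)$.

It follows that the stabilizer of $\widetilde H$ in $A$ preserves a very general orbit, hence acts trivially on the base of the orbit fibration. The order of this stabilizer is $\deg\widetilde H/\deg H_t\geqq\eps(X)/(2^n\eta)^n$, which tends to infinity.
\end{proof}

\subsection{Actions of large nilpotency class}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $E$ be an elliptic curve, let $b$ be a translation of order $p$, and put $E'=E/\langle b\rangle$. Multiplication by $p$ on $E'$ factors as $E'\to E\to E'$ and has Galois group $(\ZZ/p)^2$. So the cover $E'\to E$ is obtained by extracting a $p$-th root of a $b$-invariant function $f$ on $E$. By Tsen's theorem, $f$ is the norm of some $\theta\in\CC(E)^*$.

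Write the group $\CC(E)^*/\CC(E)^{*p}$ additively. The norm acts on it as $(b-1)^{p-1}$. Put $\theta_j=(b-1)^{p-j}\theta$ for $1\leqq j\leqq d$. Then $\theta_1=f$, $(b-1)\theta_1=0$ and $(b-1)\theta_{j+1}=\theta_j$. Let $b$ act diagonally on $E^d$, and let $\theta_j^{(l)}$ be the pull-back of $\theta_j$ from the $l$-th factor. The classes
\[
f_j=\theta_j^{(1)}+\theta_{j-1}^{(2)}+\dots+\theta_1^{(j)}\qquad(1\leqq j\leqq d)
\]
satisfy $(b-1)f_1=0$ and $(b-1)f_{j+1}=f_j$.

Let $X_j$ be a variety with function field $\CC(E^j)(f_1^{1/p},\dots,f_j^{1/p})$, and let $X_0$ be a point. The class $f_j$ differs from $\theta_1^{(j)}$ by a class coming from $E^{j-1}$. Therefore $X_j\dashrightarrow X_{j-1}$ is a fibration with fibre $E'$, and the $f_j$ are linearly independent. A general type quotient contracts every covering family of elliptic curves. By induction, $X_d$ has no general type quotients.

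The span of the $f_j$ is $b$-invariant, so $\CC(X_d)$ is Galois over $\CC(E^d)^b$. The Galois group $G$ has order $p^{d+1}$. By Kummer theory, its normal subgroup $M=\Gal(\CC(X_d)/\CC(E^d))$ is dual to this span as a $\langle b\rangle$-module. Hence $(b-1)^{d-1}M\neq0$, and $G$ has class at least $d$.
\end{proof}

\begin{rem}
The factor $v(X)$ in Theorem \ref{main} cannot be replaced by $v(X)^\kappa$ with $\kappa<1$, even if nilpotent subgroups of any class are allowed. For large $m$, the alternating group of degree $m$ acts on a curve $C$ with $\deg K_C=m!/84$ (\cite{Co80}), and its nilpotent subgroups have order at most $2^{m-1}$ (\cite{Di67}). Take $X=C\times\mathbb P^{d-1}$.
\end{rem}

\section{Calculations on Abelian varieties over function fields}
\label{AV}

Here we prove the following auxiliary result. Recall that the \emph{trace} of an Abelian variety over $\CC(Y)$ is its largest Abelian subvariety that is obtained by base change from $\CC$.

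\begin{thm}
\label{torsion}
Let $Y$ be a variety without general type quotients, and let $\cA$ be an Abelian variety over $K=\CC(Y)$ with zero trace. Then the finite subgroups of $\cA(K)$ have order bounded in terms of $\dim\cA$.
\end{thm}

We first fix some notation. Let $Y$ be any smooth projective variety, and let $\cA$ be a $g$ dimensional Abelian variety over $K=\CC(Y)$ with a polarization $\lambda$. Let $L$ be the square of the pull-back of the Poincar\'e bundle along $(\mathrm{id},\lambda)$. It is symmetric and rigidified. Geometrically it is a fourth power, so it is very ample and projectively normal. Fix $\ell\geqq\deg_L\cA$. The degree of a closed subset means the sum of the degrees of its components.

\begin{lem}
\label{zero}
The following hold over $\overline K$.
\begin{enumerate}
\item The fixed locus of an automorphism $u\neq1$ of $(\cA,\lambda)$ is a proper subgroup whose degree is bounded in terms of $g$ and $\ell$.
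\item Let $\Sigma$ be a finite subgroup and let $\gamma>0$. Suppose that a non-zero section of some $L^k$ has order greater than $\gamma k$ at all points of $\Sigma$. Then there is an Abelian subvariety $B\neq\cA$ such that $|\Sigma:\Sigma\cap B|\deg B$ is bounded in terms of $g$, $\ell$ and $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply B\'ezout's inequality to the diagonal and the graph of $u$, which both have degree at most $2^g\ell$. Part (2) is Philippon's zero estimate (Th\'eor\`eme 2.1 in \cite{Ph86}), applied to a high power of the section.
\end{proof}

Let $K'=K(\cA[3])$. This field has degree at most $3^{4g^2}$ over $K$, and $\cA$ is semistable over it. Choose a smooth projective model $\pi\colon Y'\to Y$ of $K'$ on which $\cA$ extends to an Abelian scheme outside a simple normal crossing divisor. The Hodge bundle extends to a nef vector bundle $\omega$ on $Y'$ (\cite{Ka81}). At a prime divisor $v$ of $Y'$, it is the cotangent space of the N\'eron model along the zero section. Let $\Phi_v$ be the group of geometric components of the special fibre of this model.

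Let $D$ be the reduced divisor on $Y$ along which $\cA/K$ has bad reduction. Call $v$ \emph{bad} if it dominates a component of $D$. Given a movable curve class $\alpha'$ on $Y'$, put $w_v=v\cdot\alpha'\geqq0$ and $h=c_1(\omega)\cdot\alpha'\geqq0$.

\begin{prop}
\label{height}
There is a constant $c=c(g,\ell)>0$ with the following property. Let $\Sigma\leqq\cA(K)$ be finite. Let $\gamma>0$ be such that no non-zero section of any $L^k$ has order greater than $\gamma k$ at all points of $\Sigma$. Let $S$ be a set of bad divisors at which $\Sigma$ reduces into the identity component. Then
\[
\sum_{v\in S}w_v\big(c\,|\Phi_v|^{1/g}-\gamma\big)\leqq\gamma h.
\]
\end{prop}

\begin{proof}
For a prime divisor $v$ of $Y'$, let $\CC_v$ be the completed algebraic closure of $K'$ at $v$, where a uniformizer of $K'$ has absolute value $\exp(-1)$. We have the product formula $\sum_v w_v\log|f|_v=0$ for $f\in K'^*$. Give $L$ its canonical metric over $\CC_v$, for which the isomorphisms $[n]^*L\cong L^{n^2}$ are isometries. On the points reducing into the identity component, it is the metric defined by the rigidified extension of $L$.

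Let $k=n^2$, where $n$ is a large multiple of $|\Sigma|$. Put $V=H^0(\cA_{K'},L^k)$ and $r=\dim V$, and fix $0\neq\xi\in\det V$. We write $\|\cdot\|_v$ for the supremum norm on $V\otimes\CC_v$ and for the norm that it induces on the determinant. Recall that determinant norms are multiplicative in short exact sequences with subspace and quotient norms.

\emph{Step 1: a lower bound.} Fix $0\neq\sigma\in H^0(\cA,L)$. Then $\|[n]^*\sigma\|_v=\|\sigma\|_v$. The elements of the theta group of $L^k$ preserve the canonical metrics up to constants, so those of finite order are isometries at all places. The theta group acts irreducibly on $V\otimes\overline K$ (\cite{Mu66}). Hence, over a finite extension of $K'$, the space $V$ has a basis all of whose members have norm $\|\sigma\|_v$ at every place above $v$, for all $v$. Hadamard's inequality and the product formula give
\begin{equation}
\label{lower}
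-\sum_vw_v\log\|\xi\|_v\geqq-C_0r,
\end{equation}
where $C_0=\sum_v w_v\log\|\sigma\|_v$ does not depend on $k$.

\emph{Step 2: an upper bound.} Filter $V$ by the order of vanishing along $\Sigma$. Translation by a point of $\Sigma$ lifts to an isometry of $L^k=[n]^*L$. So taking leading terms embeds the $j$-th graded piece into the generic fibre of $(\Sym^j\omega)^{\oplus|\Sigma|}$, and only $j\leqq\gamma k$ occur. Let $\cG_j$ be the saturated subsheaf with this generic fibre. The bundle $\omega^\vee\otimes\det\omega\cong\bigwedge^{g-1}\omega$ is nef, so $c_1(\cG_j)\cdot\alpha'\leqq jh\rk\cG_j$. The line bundle $\bigotimes_j\det\cG_j$ therefore defines norms $|\cdot|_v$ on $\det V$ such that
\begin{equation}
\label{upper}
-\sum_vw_v\log|\xi|_v\leqq\gamma krh.
\end{equation}

Formal coordinates on the N\'eron model identify the kernel of reduction with an open unit polydisc. Let $\|\cdot\|'_v$ be the supremum norm over the translates by $\Sigma$ of the closed polydisc of radius $\exp(-1)$. By Cauchy's inequality, the leading term of a section $s$ of order $j$ along $\Sigma$ has norm at most $\|s\|_v$, and also at most $\exp(j)\|s\|'_v$. Thus
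\begin{equation}
\label{Cauchy}
|\xi|_v\leqq\|\xi\|_v\qquad\text{and}\qquad|\xi|_v\leqq\exp(\gamma kr)\|\xi\|'_v.
\end{equation}

We claim that, for $v\in S$ and large $k$,
\begin{equation}
\label{gain}
\|\xi\|'_v\leqq\exp\big(-c\,|\Phi_v|^{1/g}kr\big)\|\xi\|_v.
\end{equation}
The proposition follows by combining \eqref{lower}--\eqref{gain}, dividing by $kr$ and letting $k\to\infty$. Since $\|\cdot\|'_v\leqq\|\cdot\|_v$, it is enough to find a subspace of $V\otimes\CC_v$ of dimension at least $c_1r$ on which $\|\cdot\|'_v\leqq\exp(-c_2|\Phi_v|^{1/g}k)\|\cdot\|_v$, where $c_1,c_2>0$ only depend on $g$ and $\ell$.

\emph{Step 3: the case where $\cA_{K'}$ has good reduction at $v$.} Here $\Phi_v=0$. As $v$ is bad, the inertia group of $K'/K$ acts non-trivially on the polarized special fibre (\cite{ST68}). It fixes the reduction of $\Sigma\leqq\cA(K)$. Apply Lemma \ref{zero}(1) to the special fibre. It shows that this reduction lies in the zero set of a non-zero section of $L^{k_1}$, where $k_1=k_1(g,\ell)$. Lift that section to a section $\sigma_1$ over the strict henselization at $v$. Then $\|\sigma_1\|_v=1$ and $\|\sigma_1\|'_v\leqq\exp(-1)$. The supremum norm is multiplicative, since the special fibre is integral. Put $m=\lfloor k/(2k_1)\rfloor$. The subspace $\sigma_1^mH^0(L^{k-mk_1})$ has dimension at least $2^{-g}r$, and $\|\cdot\|'_v\leqq\exp(-m)\|\cdot\|_v$ on it.

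\emph{Step 4: the case of toric rank $q\geqq1$.} We use Raynaud's uniformization and the Fourier expansion of theta functions (\cite{BL91}, Chapter II of \cite{FC90}). We have $\cA(\CC_v)=E(\CC_v)/\Gamma$, where $E$ is an extension of an Abelian variety with good reduction by a torus with character lattice $M\cong\ZZ^q$. The valuation map $E(\CC_v)\to\Hom(M,\mathbb R)$ embeds $\Gamma$ into $\Hom(M,\ZZ)$ with quotient $\Phi_v$. Points reducing into the identity component have valuation $0$ in the real torus $\Theta=\Hom(M,\mathbb R)/\Gamma$.

The bundle $L$ determines an injection $\phi\colon\Gamma\to M$, and a Euclidean scalar product on $\Hom(M,\mathbb R)$ such that $(z,u)=u(\phi(z))$ for $z\in\Gamma$. We use it to view $M$ as a lattice containing $\Gamma$. Computing the Gram determinant of $\Gamma$ gives
\[
\vol(\Theta)^2=|\Phi_v|\cdot|M:\phi(\Gamma)|\geqq|\Phi_v|.
\]

On $E$, the canonical metric at a point of valuation $u$ is the model metric multiplied by the exponential of $-(u,u)/2$ plus a linear function of $u$. On the points of a given valuation, the supremum of a Fourier series is the maximum of the suprema of its terms. Group the terms according to their classes in $M/k\phi(\Gamma)$ and complete the square. This gives a decomposition $V\otimes\CC_v=\bigoplus_yV_y$ into subspaces of equal dimension, indexed by the points $y$ of a coset of $\frac1kM/\Gamma$ in $\Theta$. For $s_y\in V_y$, the supremum of $|\sum_y s_y|$ over the points of valuation $u$ equals
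\[
\max_y\ \|s_y\|_v\exp\big(-k\dist(u,y)^2/2\big).
\]

Put $\varrho=|\Phi_v|^{1/(2q)}/4$. The ball of radius $\varrho$ around $0\in\Theta$ has volume at most $(2\varrho)^q\leqq\vol(\Theta)/2$. So for large $k$ at least a third of the points $y$ lie outside it. The polydiscs defining $\|\cdot\|'_v$ consist of points of valuation $0$. On the sum of the corresponding subspaces $V_y$ we therefore have $\|\cdot\|'_v\leqq\exp(-k|\Phi_v|^{1/q}/32)\|\cdot\|_v$. As $q\leqq g$, this proves \eqref{gain}.
\end{proof}

The other ingredient is a standard inequality of Arakelov type (compare \cite{Br20}). Suppose that the moduli map of $(\cA,\lambda)$ is a generically finite morphism from $Y$ onto its image in the Satake compactification. The pull-back $\Lambda$ of the ample Hodge $\QQ$-line bundle is then nef and big, and $\pi^*\Lambda=\det\omega$ (Chapter V of \cite{FC90}).

\begin{lem}
\label{Arakelov}
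In this situation $K_Y+D-c'\Lambda$ is pseudo-effective for a constant $c'=c'(g)>0$.
\end{lem}

\begin{proof}
Let $\varphi$ be a local weight of the Hodge metric on $\Lambda$. Its curvature $\theta$ is the pull-back of an invariant K\"ahler form on the Siegel space, so it is a K\"ahler form on a dense Zariski open set. The Siegel space has non-positive bisectional curvature, and its holomorphic sectional curvature is bounded above by a negative constant. Both properties pass to submanifolds. Hence $\operatorname{Ric}\theta\leqq-c'\theta$ with $c'=c'(g)>0$.

Let $f$ be the density of $\theta^{\dim Y}$ in local coordinates, and let $z$ be a local equation of $D$. Then $\psi=\log(f|z|^2)-c'\varphi$ is a weight on $K_Y+D-c'\Lambda$ which is plurisubharmonic on a dense Zariski open set. It is bounded above near the general point of any divisor not contained in $D$, since the period map is holomorphic there. Near a general point of $D$, the function $f|z|^2$ is bounded by the Schwarz lemma, and $\varphi=O(\log|\log|z||)$ because the Hodge metric has logarithmic singularities. So $\psi$ extends as a plurisubharmonic weight in codimension one, and therefore everywhere.
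\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Suppose that there are $Y_i$ and $\cA_i$ as in the theorem, with $\dim\cA_i$ fixed, and finite groups $\Sigma_i\leqq\cA_i(K_i)$ with $|\Sigma_i|\to\infty$. Replacing $\cA_i$ by $(\cA_i\times\cA_i^\vee)^4$ (Zarhin's trick), we may assume that the $\cA_i$ carry polarizations $\lambda_i$ of bounded degree. Among all sequences with these properties choose one for which $g=\dim\cA_i$ is minimal, and fix a common bound $\ell$.

We claim that $|\Sigma_i\cap B_i|$ is bounded whenever the $B_i$ are proper closed subgroups of bounded degree, defined over $\overline{K_i}$. Otherwise choose, along a subsequence, such $B_i$ of minimal dimension with $|\Sigma_i\cap B_i|\to\infty$. We may take them connected. The intersection of $B_i$ with a different Galois conjugate has bounded degree and smaller dimension, and it contains $\Sigma_i\cap B_i$. So $B_i$ is defined over $K_i$ for large $i$. This contradicts the minimality of $g$.

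By the claim and Lemma \ref{zero}(1), for large $i$ no non-trivial automorphism of $(\cA_i,\lambda_i)$ fixes $\Sigma_i$ pointwise. Polarized Abelian varieties with an embedding of a given finite group, and without automorphisms preserving these data, have a fine moduli space. It is quasi-finite over the coarse moduli space of polarized Abelian varieties. Replace $Y_i$ by a suitable smooth projective model of its image in this space. The new $Y_i$ still has no general type quotients, the trace is still zero, and the claim still holds. In particular $\dim Y_i>0$. Now Lemma \ref{Arakelov} applies.

Drop the index $i$. Let $\alpha$ be a movable class on $Y$, and put $\alpha'=\pi^*\alpha$. Then $h\leqq3^{4g^2}\Lambda\cdot\alpha$ and $D\cdot\alpha\leqq\sum_{v\text{ bad}}w_v$. Fix a large integer $m$ and a small $\gamma>0$. We apply Proposition \ref{height} twice.

A non-zero section of $L^k$ has order at most $k\ell$ at the origin. So the proposition applies to the trivial group, the constant $\ell$, and the bad $v$ with $|\Phi_v|>m$. Next, the group $m!\,\Sigma$ has index at most $m!^{2g}$ in $\Sigma$. By the claim and Lemma \ref{zero}(2), for large $i$ the proposition also applies to $m!\,\Sigma$, the constant $\gamma$, and the bad $v$ with $|\Phi_v|\leqq m$. Together these give
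\[
D\cdot\alpha\leqq\Big(\frac{\ell}{cm^{1/g}-\ell}+\frac{\gamma}{c-\gamma}\Big)3^{4g^2}\,\Lambda\cdot\alpha.
\]
Choose $m$ and $\gamma$ so that the coefficient is at most $c'/2$. For large $i$ the inequality holds for all $\alpha$, so $(c'/2)\Lambda-D$ is pseudo-effective. By Lemma \ref{Arakelov}, so is $K_Y-(c'/2)\Lambda$. Thus $Y$ is of general type, a contradiction.
\end{proof}

\begin{cor}
\label{abfib}
Let $G\leqq\Bir(X)$ be finite. Let $X\dashrightarrow Y$ be a $G$-equivariant fibration whose fibre is birational to an Abelian variety of dimension $g$, and suppose that $Y$ has no general type quotients. Let $N$ be the kernel of the action on $Y$. Then a complex Abelian variety $B$ of dimension at most $g$ acts birationally and faithfully on $X$, conjugation by $G$ induces algebraic automorphisms of $B$, and $|N:N\cap B|$ is bounded in terms of $g$.
\end{cor}

\begin{proof}
The generic fibre is birational over $K=\CC(Y)$ to its Albanese torsor, which is a torsor under an Abelian variety $\cA$. The group $G$ acts regularly and semilinearly on both. Let $B_K\subseteq\cA$ be the trace. Then $B$ acts by translations, and $G$ acts on $B$ by functoriality. This action is $\CC$-linear because $G$ fixes $\CC$. By Minkowski's bound, $N\cap\cA(K)$ has bounded index in $N$. Its image in $\cA/B_K$, which has zero trace, has bounded order by Theorem \ref{torsion}. Finally, the torsion points of $B(K)$ lie in $B(\CC)$.
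\end{proof}

\section{Proof of the Main Theorem}
\label{PMT}

We begin with the non-uniruled varieties that cannot be decomposed further.

\begin{thm}
\label{primitive}
Let $F$ be a smooth projective non-uniruled variety of dimension $n\geqq1$, without general type quotients and not birational to an Abelian variety. Let $H$ be an ample divisor on $F$. Suppose that every fibration which is canonical for $(F,H)$, and whose fibre has dimension strictly between $0$ and $n$, has fibre of general type. Then every finite group $N\leqq\Aut(F)$ preserving $H$ has order bounded in terms of $n$.
\end{thm}

\begin{proof}
Suppose that $(F_i,H_i,N_i)$ satisfy the hypotheses and $|N_i|\to\infty$. Applying the hypotheses to the orbit fibration, we see that $\Bir^0(F_i)=0$.

The divisor $K_{F_i}$ is pseudo-effective but not big. Choose a rational $\theta_i>0$ such that $\vol(K_{F_i}+\theta_iH_i)\leqq1/i$. By \cite{BCHM10}, the big divisor $K_{F_i}+\theta_iH_i$ has a finitely generated section ring. Its ample model $X_i$ carries an ample $\QQ$-divisor $K_{X_i}+\Delta_i$ of the same volume, with $\Delta_i\geqq0$. All automorphisms of $(F_i,H_i)$, semilinear ones included, act on $X_i$ and preserve the class of this divisor. Put $L_i=(K_{X_i}+\Delta_i)/\delta_i$, where the rational number $\delta_i$ is chosen so that $1\leqq\eps(X_i)<2$. By \eqref{basic} we have $\delta_i\to0$. So $(X_i,L_i,1)$ is admissible.

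Apply Proposition \ref{round} to it. The fibres $W_i$ have bounded degree and satisfy $K_{W_i}\leqq\delta'_iL_i$ with $\delta'_i\to0$. Hence the canonical volumes of their resolutions tend to zero. By Theorem \ref{HMX}, they are not of general type for large $i$. The hypothesis then forces $W_i=X_i$. In particular $L_i^n$ is bounded.

Choose Abelian subgroups $A_i\leqq N_i$ with $|A_i|\to\infty$. The class of $L_i$ descends to $X_i/A_i$, and $\eps(X_i/A_i)\leqq(L_i^n/|A_i|)^{1/n}\to0$. Rescale $L_i$ so that $1\leqq\eps(X_i/A_i)<2$. Now $(X_i,L_i,A_i)$ is admissible and $\eps(X_i)\to\infty$.

Apply Proposition \ref{round} again. The new fibres satisfy $\eps(W_i)\geqq\eps(X_i)$, so Proposition \ref{action} applies to them. Refine by their orbit fibrations. We obtain fibrations $X_i\dashrightarrow Y_i$ whose fibres are birational to Abelian varieties, and subgroups of $A_i$ of unbounded order which act trivially on $Y_i$. The variety $Y_i$ has no general type quotients, since $F_i$ has none. By Corollary \ref{abfib}, for large $i$ a non-zero complex Abelian variety acts birationally and faithfully on $X_i$. This contradicts $\Bir^0(F_i)=0$.
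\end{proof}

\begin{prop}
\label{step}
Let $X$ be a variety of dimension $d\geqq1$ without general type quotients, and let $G\leqq\Bir(X)$ be finite. There is a $G$-equivariant fibration $X\dashrightarrow Y$ with $\dim Y<d$, such that the kernel $N$ of the action on $Y$ has an Abelian subgroup $N_0$ with the following properties.
\begin{itemize}
\item The number of generators of $N_0$, the index $|N:N_0|$ and the index of the centralizer of $N_0$ in $G$ are bounded in terms of $d$.
\item If $X$ is non-uniruled, then $N_0\leqq\Bir^0(X)$.
\end{itemize}
\end{prop}

\begin{proof}
If $X$ is uniruled, we argue as in \cite{Gu19}. Regularize the action and run a $G$-equivariant Minimal Model Program (\cite{BCHM10}). It ends with a Mori fibre space over some $Y$. The generic fibre is a terminal Fano variety over $K=\CC(Y)$. By \cite{Bi21}, a bounded multiple of its anticanonical divisor is very ample and has a space of sections of bounded dimension $m$. This embeds $G$ into $\GL(m,K)\rtimes\Aut(K/\CC)$, with $N=G\cap\GL(m,K)$. By Jordan's theorem, in the form given in Section 4 of \cite{Gu19}, $N$ has a characteristic Abelian subgroup $N_0$ of bounded index. It is diagonalizable, so $m$ elements generate it. The group $G$ permutes its at most $m$ common eigenspaces. An element which preserves each of them centralizes $N_0$, because it fixes the roots of unity.

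Now let $X$ be non-uniruled. Consider the $G$-equivariant fibrations whose fibre $F$ has positive dimension and is not of general type. The map to a point is one of them. Choose one, $X\dashrightarrow Y$, with $\dim F$ minimal. After regularization it is a morphism of smooth projective varieties with regular $G$-actions. Let $H$ be the restriction to $F$ of a $G$-invariant ample divisor on $X$.

The variety $F$ is non-uniruled, and $N$ acts faithfully on it. The fibre of $F\dashrightarrow F_\gt$ has positive dimension and is not of general type, so by refinement and minimality $F_\gt$ is a point. For the same reason, the hypothesis of Theorem \ref{primitive} on canonical fibrations holds. If $F$ is not birational to an Abelian variety, then $|N|$ is bounded and we take $N_0=1$. Otherwise take $N_0=N\cap B$, with $B$ as in Corollary \ref{abfib}. It is generated by $2d$ elements. It is centralized by the kernel of the action of $G$ on $B$, which has bounded index by Minkowski's bound.
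\end{proof}

\begin{thm}
\label{AlmostMain}
There are constants $r(d)$ and $J(d)$ with the following property. If $X$ has dimension at most $d$ and has no general type quotients, then every finite group $G\leqq\Bir(X)$ is generated by $r(d)$ elements, and has a nilpotent subgroup of class at most $d$ and index at most $J(d)$.
\end{thm}

\begin{proof}
We use induction on $d$, the case of a point being trivial. Take $Y$, $N$ and $N_0$ from Proposition \ref{step}. The variety $Y$ has no general type quotients, so the inductive hypothesis applies to $G/N\leqq\Bir(Y)$. This bounds the number of generators of $G$, and the same bound holds for all subgroups of $G$.

Let $G_1$ be the intersection of the centralizer of $N_0$ with the preimage of a subgroup of $G/N$ of class at most $d-1$ and index at most $J(d-1)$. It has bounded index in $G$. The group $G_1/(G_1\cap N_0)$ has a normal subgroup of bounded order with quotient of class at most $d-1$. By Lemma \ref{Hall}, it has a subgroup of class at most $d-1$ and of bounded index. Since $G_1\cap N_0$ is central in $G_1$, the preimage of this subgroup has class at most $d$.
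\end{proof}

\begin{proof}[Proof of Corollary \ref{CY}]
A dominant rational map from $X$ to a non-uniruled variety $Z$ with $0<\dim Z<d$ would give a subsheaf of $\Omega_X$ of rank $\dim Z$ with pseudo-effective determinant. Stability excludes this. Hence $X$ has no general type quotients. By \cite{GHS03} it also follows that the variety $Y$ in Proposition \ref{step} is rationally connected or a point.

Stability gives $H^0(X,\Omega_X)=0$. An Abelian variety acting faithfully maps to the Albanese variety with finite kernel, so $\Bir^0(X)=0$. Thus $N_0=1$ and $|N|$ is bounded. By \cite{PS16} and \cite{Bi21}, the group $G/N\leqq\Bir(Y)$ has an Abelian subgroup whose index is bounded in terms of $d$. Apply Lemma \ref{Hall} to its preimage, using the bound $r(d)$ of Theorem \ref{AlmostMain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{C} we may assume that $X$ is a complex variety. Put $e=d-\dim X_\gt$. The fibration $X\dashrightarrow X_\gt$ is $G$-equivariant. Let $G_0$ be the kernel of the action on $X_\gt$. By Theorem \ref{HMX} we have $|G:G_0|\leqq c(d-e)\,v(X)$, where $c(0)=1$.

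The group $G_0$ acts faithfully on the fibre, which has dimension $e$ and no general type quotients (Proposition \ref{gt}). Let $H$ be the intersection of all subgroups of $G_0$ of index at most $J(e)$. By Theorem \ref{AlmostMain}, it is nilpotent of class at most $e$. Its index in $G_0$ is bounded in terms of $e$, because $G_0$ is generated by $r(e)$ elements. It is characteristic in $G_0$, hence normal in $G$. This proves the theorem.
\end{proof}

\end{document}
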